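\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dfn}[1]{\textbf{#1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\stp}{\mathfrak{f}}
\newcommand{\Calk}{\mathrm{Calk}}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{The Chord Conjecture for Plumbings along Wild Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnol'd's chord conjecture predicts that every closed Legendrian submanifold of a closed contact manifold has a Reeb chord. We prove it for the boundary of a plumbing of cotangent bundles of closed oriented manifolds along any connected graph that is neither Dynkin nor extended Dynkin. The Legendrian and the contact form are arbitrary. The proof combines Calabi-Yau duality for Reeb pushoffs of the Legendrian with a study of quiver representations modulo operators of finite rank.
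\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and Goals}

A \dfn{Reeb chord} of a Legendrian submanifold $\Lambda$ is a Reeb trajectory of positive length with both ends on $\Lambda$. The chord conjecture, which goes back to Arnol'd \cite{arnold}, asserts that such a trajectory exists whenever $\Lambda$ and the ambient contact manifold are closed. Mohnke \cite{mohnke} proved it for boundaries of subcritical Stein manifolds, Hutchings and Taubes \cite{ht} proved it in dimension three, and Zhou \cite{zhou} proved it for boundaries of Liouville domains with vanishing symplectic cohomology.

In higher dimensions, less is known once the filling has nontrivial Floer theory. Some results restrict the Legendrian, asking it to bound a suitable exact Lagrangian \cite{ritter} or to be a conormal \cite{bcs}. Others exploit a special feature of the ambient manifold. Guo and Zhou \cite{gz} treat $ST^*T^3$ and several further families, Bro\'ci\'c and Cant \cite{bc} give a criterion in terms of the BV structure on symplectic cohomology, and Shelukhin \cite{shelukhin} gives one related to orderability; see also \cite{rabah}.

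Hu, Shende, and Wang \cite{hsw} recently described a categorical approach for boundaries of Weinstein manifolds. A Legendrian without chords would force unusual behavior on a partially wrapped Fukaya category, and one might hope to exclude that behavior on formal grounds. They show that it does occur among abstract smooth dg categories, even in the presence of a relative Calabi-Yau structure. A proof along these lines must therefore use the particular category at hand. Our goal is to give such a proof for plumbings, where the wrapped Fukaya category is nonzero and typically grows exponentially.

\subsection{Results}

All graphs are finite and connected, with loops and multiple edges allowed. A graph is \dfn{wild} if it is neither a Dynkin diagram of type $A$, $D$, $E$ nor an extended Dynkin diagram of type $\widetilde A$, $\widetilde D$, $\widetilde E$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a wild graph and let $n\geq 3$. Assign a closed connected oriented $n$-manifold $Q_u$ to each vertex $u$, and let $X$ be a plumbing of the cotangent bundles $T^*Q_u$ along $\Gamma$, with any signs at the plumbing points. For every contact form on $\partial_\infty X$, every nonempty closed Legendrian submanifold has a Reeb chord.
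\end{thm}

The Legendrian need not be orientable, have vanishing Maslov class, or admit a filling or an augmentation, and the contact form may be degenerate. The same statement for $n=2$ is contained in \cite{ht}. As far as we know, Theorem~\ref{thm:main} is new even when $\Gamma$ is a tree and every $Q_u$ is a sphere.

The theorem rests on an algebraic statement. Let $A$ be the dg category of cocores of $X$, whose objects are the vertices of $\Gamma$; see Section~\ref{ssec:plumbing}. A module is \dfn{proper} if its value on each object has finite-dimensional homology. Tensor products over categories are derived.

\begin{thm}\label{thm:alg}
Let $\Gamma$ be wild. Let $\cB$ be a smooth dg category whose objects are the vertices of $\Gamma$ and one further object $*$, and suppose that the dg quotient $\cB/*$ is identified with $A$, vertex by vertex. Let $D$ be a left and $D'$ a right $\cB$-module such that
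\begin{enumerate}
\item[(a)] $D(*)$ and $D'(*)$ have finite-dimensional homology,
\item[(b)] $A\otimes_\cB D\simeq 0$ and $D'\otimes_\cB A\simeq 0$, and
\item[(c)] $D'\otimes_\cB D$ has finite-dimensional homology.
\end{enumerate}
Then $D$ or $D'$ is proper.
\end{thm}

If $\Lambda$ has no chords, a Lagrangian that joins a negative to a positive Reeb pushoff of $\Lambda$ represents modules satisfying (a)--(c). Duality shows that neither module is proper, and Theorem~\ref{thm:main} follows.

\begin{rem}
We use wildness to find an extended Dynkin subgraph and one more edge. We make no claim about the remaining graphs. They include the single vertex, which is the case of an arbitrary cosphere bundle.
\end{rem}

Several ingredients come from earlier work. The plan of turning a chordless Legendrian into an anomaly in a partially wrapped category is that of \cite{hsw}, although we prove the reduction we need directly. Our Lagrangians are open versions of Mohnke's \cite{mohnke}, and the link between duality and the Reeb pushoffs of a Legendrian originates in \cite{sabloff,ees}. Modules up to finite rank were introduced by Efimov \cite{efimov} and related to Rabinowitz Floer theory in \cite{ggv}. The cocycle in Section~\ref{ssec:cocycle} is an instance of Van den Bergh's double bracket \cite{vdb}.

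\subsection{Plan of the Paper}

Section~\ref{sec:wrapped} collects the facts about wrapped Fukaya categories that we use and derives a duality lemma from them. In Section~\ref{sec:almost}, we replace the modules of Theorem~\ref{thm:alg} by vector spaces on which $A$ acts up to finite rank. Section~\ref{sec:alg} proves Theorem~\ref{thm:alg}, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}.

\section{Wrapped Fukaya Categories}\label{sec:wrapped}

This section fixes conventions and states the results that we quote. We work over $k=\overline{\mathbb F}_2$ and without gradings, so a complex is a vector space with a square-zero endomorphism. Equivalently, all categories are linear over the graded field $k[\tau^{\pm1}]$ with $|\tau|=1$. Every exact cylindrical Lagrangian that avoids the stop is then an object. Gradings play no role in the proofs of the quoted results. We replace $A_\infty$ categories by quasi-equivalent dg categories.

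\subsection{Stops and Wrapping}

Let $X$ be a Weinstein manifold and let $\stp\subset\partial_\infty X$ be a closed Legendrian, possibly empty or disconnected. We use the following properties of the partially wrapped Fukaya category $\cW(X,\stp)$, whose morphism spaces have homology $HW_\stp$.

\begin{enumerate}
\item[(W1)] $HW_\stp(L,K)$ is the direct limit of the Floer cohomology groups $HF(L^+,K)$ over positive isotopies $L\rightsquigarrow L^+$ that avoid $\stp$. One may wrap $K$ negatively instead. The group $HF$ is invariant under exact cylindrical isotopies that keep the two Lagrangians disjoint at infinity. A positive isotopy $(L_s)_{s\ge0}$ is cofinal if $\int_0^\infty\min\beta(\partial_s\partial_\infty L_s)\,ds=\infty$ for some contact form $\beta$ on the complement of $\stp$. See \cite[\S3 and Lemma 3.29]{gps1} and \cite[\S2]{gps2}.

\item[(W2)] The cocores of $X$, together with one linking disk for each component of $\stp$, generate $\cW(X,\stp)$. Removing a component of $\stp$ is the dg quotient by its linking disk. These are the generation and stop removal theorems of \cite{gps2}; see also \cite{cdgg}.

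\item[(W3)] Let $X^+$ be the Weinstein manifold obtained by gluing two copies of $X$ along the ribbon $D^*\stp$ \cite{avdek}. Up to twisted complexes, $\cW(X^+)$ is the homotopy pushout of two copies of the functor $\cW(T^*\stp)\to\cW(X,\stp)$, which takes cotangent fibers to linking disks. This is the gluing theorem of \cite{gps2}.

\item[(W4)] The wrapped category of a Weinstein manifold is smooth and weakly Calabi-Yau \cite{ganatra,cdgg}. Hence $\Hom(P,P')$ and $\Hom(P',P)$ have the same finite dimension for any two proper modules \cite[Lemma 3.4]{keller}.
\end{enumerate}

Here \dfn{smooth} means that the diagonal bimodule is perfect, and $\Hom$ is taken in the derived category.

\subsection{Duality}

Doubling carries (W4) over to categories with stops.

\begin{lem}\label{lem:duality}
The category $\cW(X,\stp)$ is smooth. Suppose that $\stp=\stp_0\sqcup\stp_1$ and that $P_0$, $P_1$ are proper modules, both left or both right, such that $P_i$ vanishes on the linking disks of $\stp_{1-i}$. Then
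\[\dim\Hom(P_0,P_1)=\dim\Hom(P_1,P_0).\]
\end{lem}

\begin{proof}
By (W3), there is a fold functor that makes $\cW(X,\stp)$ a retract of $\cW(X^+)$. The diagonal of $\cW(X,\stp)$ is thus a retract of the bimodule induced from the diagonal of $\cW(X^+)$, and that bimodule is perfect by (W4).

A module over the pushout is a pair of modules with an identification of their restrictions to $\cW(T^*\stp)$. Let $P_i^+=(P_i,P_i)$, glued by the identity. It is proper because the two copies of $\cW(X,\stp)$ generate the pushout. The restrictions of $P_0$ and $P_1$ are supported on different components of $T^*\stp$, so there are no morphisms between them in either direction. Hence $\Hom(P_i^+,P_{1-i}^+)\cong\Hom(P_i,P_{1-i})^{\oplus2}$, and (W4) applies.
\end{proof}

\subsection{Plumbings}\label{ssec:plumbing}

Replace each edge of $\Gamma$ by two opposite \dfn{arrows} $g$ and $g^*$, with $g^{**}=g$. We write $s(g)$ and $t(g)$ for source and target, and we compose paths from right to left.

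\begin{thm}[Karabas--Lee {\cite[Theorem 1.1]{kl}}]\label{thm:kl}
For $n\geq3$, the cocores of the plumbing $X$ span a subcategory of $\cW(X)$ quasi-equivalent to a semifree dg category $A$ with finitely many generators. These are the arrows, which are closed; the generators of a semifree model of $C_*(\Omega(Q_u\setminus\mathrm{pt}))$ at each vertex $u$; and one endomorphism $w_u$ of each vertex, with
\begin{equation}\label{eq:dw}
dw_u=\sigma_u+\sum_{t(g)=u}gg^*.
\end{equation}
The sum is over arrows, and $\sigma_u\in C_{n-2}(\Omega(Q_u\setminus\mathrm{pt}))$.
\end{thm}

Call the generators of the second kind \dfn{local}. After subtracting constants, we may assume that they lie in the kernel of the augmentation of the chains on the loop space. Then $\sigma_u$ and the differentials of the local generators are polynomials in the local generators without constant term. In particular, arrows occur in no differential other than \eqref{eq:dw}.

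A wild graph properly contains an extended Dynkin graph $\Gamma_1$. Since $\Gamma$ is connected, some edge not in $\Gamma_1$ has an end $v$ in $\Gamma_1$. Fix such an edge, and call its arrows
\[x\colon v\to v',\qquad y\colon v'\to v.\]

\begin{lem}\label{lem:N}
There are a finite-dimensional right $A$-module $N$ with zero differential, and a closed path $a$ at $v$ in $\Gamma_1$ of length $\ell>0$, such that:
\begin{enumerate}
\item all generators other than the arrows of $\Gamma_1$ act by zero,
\item no nonzero vector is killed by all arrows of $\Gamma_1$, and
\item $a$ does not act nilpotently.
\end{enumerate}
The dual left module has the same properties.
\end{lem}

\begin{proof}
The preprojective algebra of $\Gamma_1$ has a simple module $N$ whose dimension vector is the minimal imaginary root \cite[Theorem 1.2]{cb}. If $\Gamma_1$ is a single loop, take both arrows to act by $1$. In all cases $N_v\ne0$ and some arrow acts nontrivially. By \eqref{eq:dw}, condition (1) makes $N$ an $A$-module. Simplicity gives (2). By Burnside's theorem, the paths of positive length span $\mathrm{End}(N)$. So the closed ones at $v$ span $\mathrm{End}(N_v)$, and one of them has nonzero trace. The dual module is also simple.
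\end{proof}

\begin{ex}\label{ex:running}
Let $\Gamma$ consist of two vertices joined by three edges, and let $\Gamma_1$ contain two of the edges. We may take $N=k\oplus k$, with all four arrows of $\Gamma_1$ acting by $1$, and $a=g^*g$ for an arrow $g$ of $\Gamma_1$ that starts at $v$.
\end{ex}

\section{Almost Modules}\label{sec:almost}

Throughout this section and the next, $\cB$, $D$, and $D'$ are as in Theorem~\ref{thm:alg}. We show that $A$ acts on the homology of $D$ and $D'$ up to finite rank, and we draw linear-algebraic consequences from hypothesis (b).

\subsection{The Cell Complex}

\begin{defn}
A \dfn{left almost module} $H$ consists of vector spaces $H_u$ and a linear map $H_{s(g)}\to H_{t(g)}$ for each generator $g$ of $A$, such that each $dg$ acts with finite rank. Right almost modules are defined in the same way.
\end{defn}

Let $\Calk$ be the dg category of complexes modulo the ideal of maps of finite rank. By (a), the complex $D(*)$ is contractible in $\Calk$. A contraction extends $D$ to a dg functor $\cB/*\to\Calk$, and hence gives a dg functor $A\to\Calk$. Split $D(u)$ as the sum of its homology $H_u$ and a contractible complex. The morphisms that respect these splittings form a quasi-equivalent subcategory. Since $A$ is semifree, our functor is homotopic to one that respects them. Lifting its action on the $H_u$ to linear maps makes $H$ a left almost module. Likewise, the homology $H'$ of $D'$ at the vertices is a right almost module. We fix these lifts.

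The \dfn{cell complex} is
\[C(H',H)=\bigoplus_u H'_u\otimes H_u\ \oplus\ \bigoplus_g H'_{t(g)}\otimes H_{s(g)},\]
where $g$ runs over the generators of $A$. We call the summands \dfn{vertex cells} and \dfn{$g$-cells}, and we write a pure tensor in the $g$-cell as $p'[g]p$. For a word $z=z_1\cdots z_m$, put
\[p'[z]p=\sum_i p'z_{<i}\,[z_i]\,z_{>i}p,\]
and extend linearly in $z$. Define $d$ to be zero on vertex cells and set
\[d(p'[g]p)=p'g\otimes p+p'\otimes gp+p'[dg]p.\]
For honest modules, this is the complex obtained from the standard finite resolution of the diagonal of $A$. For almost modules, $d^2$ vanishes only up to the errors described below. If $z$ is a path of arrows, however, we have exactly
\begin{equation}\label{eq:transport}
d(p'[z]p)=p'z\otimes p+p'\otimes zp.
\end{equation}

\subsection{Comparison with the Tensor Product}

Since $\cB$ is smooth, there is a finite twisted complex $\cP$ of representable bimodules with morphisms $\iota\colon\cB\to\cP$ and $\pi\colon\cP\to\cB$ such that $\pi\iota\simeq1$. Put
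\[\widetilde C=D'\otimes_\cB\cP\otimes_\cB D.\]
This is an honest complex, and it is a finite sum of spaces $D'(s)\otimes D(t)$. A closed endomorphism of $\cP$ representing $\iota\pi$ induces a chain map $\varepsilon$ of $\widetilde C$. On homology, $\varepsilon$ factors through $D'\otimes_\cB D$, so it has finite rank there by (c). Composition gives a map from the representable bimodule at $(u,u)$ to $\cB$. Following it by $\iota$ yields chain maps $i\colon H'_u\otimes H_u\to\widetilde C$.

A map between finite sums of tensor products is \dfn{decomposable} if its components are finite sums of maps $f'\otimes f$. It is \dfn{negligible} if, in addition, $f'$ or $f$ can be taken of finite rank in each term. Two properties of a negligible map will be used. On each summand of the source, it kills the tensor product of two subspaces of finite codimension. In each summand $V'\otimes V$ of the target, its image lies in $E'\otimes V+V'\otimes E$ with $E$ and $E'$ finite-dimensional.

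\begin{lem}\label{lem:compare}
Write $C=C(H',H)$. There are decomposable maps $\mu\colon C\to\widetilde C$, $\nu\colon\widetilde C\to C$, and $\chi\colon C\to C$ such that
\[d\mu+\mu d,\qquad d\nu+\nu d,\qquad 1+\nu\varepsilon\mu+d\chi+\chi d\]
are negligible. On vertex cells, $\mu=i+d\xi$ for a decomposable map $\xi$.
\end{lem}

\begin{proof}
Decomposable maps modulo negligible ones are the morphisms of the additive envelope of $\Calk\otimes\Calk$. Sending the representable bimodule at $(s,t)$ to the pair $(D'(s),D(t))$ defines an exact functor from perfect $\cB$-bimodules to perfect complexes over $\Calk\otimes\Calk$. As functors to $\Calk$, both $D$ and $D'$ factor through $A$. So this exact functor factors through induction to $A$-bimodules.

Induction along a dg quotient takes the diagonal to the diagonal, compatibly with the composition maps. The image of the diagonal of $\cB$ is therefore $C$, and the composition map at $(u,u)$ becomes the inclusion of the vertex cell. The image of $\cP$ is $\widetilde C$. Thus $\iota$ and $\pi$ give closed morphisms $\mu$ and $\nu$ with $\nu\mu\simeq1$ and $\mu\nu\simeq\varepsilon$, and $\mu$ is homotopic to $i$ on vertex cells. Lift these morphisms and homotopies to decomposable maps. Changing $\mu$ by a negligible map makes the last identity exact.
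\end{proof}

Hypothesis (b) has the following consequence.

\begin{lem}\label{lem:exact}
Let $R$ be $k$ or $k[\zeta]$. Let $M$ be an $R$-linear right $A$-module with zero differential that is free of finite rank over $R$. There is an $R$-linear map $\rho$ from $C(M,H)$ to a finitely generated $R$-module such that $dc=0$ and $\rho(c)=0$ imply $c\in\operatorname{im}d$.
\end{lem}

\begin{proof}
Repeat the preceding proof with $M$ in place of $D'$. As the target category, use complexes of free $R$-modules modulo maps whose image is finitely generated. The complex $M\otimes_\cB\cP\otimes_\cB D$ is a finite twisted complex of complexes induced from $k$, so it is homotopically projective over $R$. Its endomorphism $\varepsilon$ factors in the derived category through
\[M\otimes_\cB D\simeq M\otimes_A(A\otimes_\cB D)\simeq0,\]
and is therefore null-homotopic. Hence the identity of $C(M,H)$ is null-homotopic in the target category. That is, $1=dh+hd+\rho$ with $h$ and $\rho$ linear over $R$ and the image of $\rho$ finitely generated.
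\end{proof}

\begin{lem}\label{lem:simple}
\begin{enumerate}
\item If some $H_u$ is infinite-dimensional, then all of them are.
\item $\ker x\subset yH_{v'}+E_0$ for a finite-dimensional subspace $E_0\subset H_v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M=k$ be concentrated at a vertex $u$, with all generators acting by zero, and let $g$ be an arrow with $t(g)=u$. If $gp=0$, then $1[g]p$ is a cycle. By Lemma~\ref{lem:exact}, it is a boundary for all $p$ in a subspace of finite codimension in $\ker g$. By \eqref{eq:dw}, the $g$-cell component of any boundary lies in $1[g]g^*H_u$. So $\ker g$ lies in the sum of $g^*H_u$ and a finite-dimensional space. Taking $g=x$ proves (2). If $H_u$ is finite-dimensional, then $g$ has finite-dimensional kernel and image, so $H_{s(g)}$ is finite-dimensional. As $\Gamma$ is connected, this proves (1).
\end{proof}

\subsection{Independent Operators}

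Put $V=H_{v'}$ and $V'=H'_{v'}$. For $j\geq1$, define
\[t_j=xa^jy,\qquad F_j=\sum_{|b|<j\ell}xbyV,\qquad F'_j=\sum_{|b|<j\ell}V'xby.\]
Here and below, $b$ runs over closed paths at $v$ in $\Gamma_1$, including the trivial path. Note that $t_iV\subset F_j$ and $V't_i\subset F_j'$ for $i<j$.

\begin{prop}\label{prop:indep}
The maps $V\to V/F_j$ and $V'\to V'/F'_j$ induced by $t_j$ have finite-dimensional kernels.
\end{prop}

\begin{proof}
We treat $V$. The argument for $V'$ is its mirror image and uses the dual of $N$. Put $m=j\ell$ and
\[K=\Bigl\{p\in V: a^jyp\in\sum_{|b|<m}byV\Bigr\}.\]
If $t_jp\in F_j$, then Lemma~\ref{lem:simple}(2) gives $a^jyp\in\sum_{|b|<m}byV+E_0$. It therefore suffices to show that $K$ is finite-dimensional. Suppose it is not.

Let $M=N[\zeta]$, where an arrow of $\Gamma_1$ acts as $\zeta$ times its action on $N$ and all other generators act by zero. This is an $A$-module because the preprojective relations are homogeneous. Choose $e\in N_v$ with $ea^j\neq0$. For $p\in K$, choose $p_b\in V$, depending linearly on $p$, with $a^jyp=\sum_{|b|<m}byp_b$. Set
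\[c(p)=e[a^jy]p+\sum_{|b|<m}e[by]p_b\in C(M,H).\]
Since $y$ acts by zero on $M$, Equation~\eqref{eq:transport} shows that $c(p)$ is a cycle. Its $y$-cell component is $\zeta^m(ea^j)[y]p$ plus terms of lower degree in $\zeta$, where $ea^j$ is computed in $N$. Its components on the cells of arrows of $\Gamma_1$ have degree less than $m$.

Extend $c$ to $K[\zeta]$ by linearity. As $K[\zeta]$ has infinite rank, there is a nonzero $\mathbf p\in K[\zeta]$, of degree $r$ say, with $\rho(c(\mathbf p))=0$. By Lemma~\ref{lem:exact}, $c(\mathbf p)$ is a boundary $d\gamma$. Let $\gamma_w$ be the part of $\gamma$ in the $w_u$-cells. Only $\gamma_w$ contributes to the arrow cells of $d\gamma$.

The $y$-cell component of $c(\mathbf p)$ has degree exactly $r+m$. It is obtained from $\gamma_w$ by applying $x$ to the factor $H_v$, so $\deg\gamma_w\geq r+m$. On the other hand, let $g$ be an arrow of $\Gamma_1$. The coefficient of $\zeta^{\deg\gamma_w+1}$ in the $g^*$-cell of $d\gamma$ is obtained by applying $g$ to the factor $N$ of the leading coefficient of $\gamma_w$. By Lemma~\ref{lem:N}(2), this is nonzero for some $g$. Hence $\deg\gamma_w+1<r+m$, which is a contradiction.
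\end{proof}

\section{Proof of the Algebraic Theorem}\label{sec:alg}

It remains to use hypothesis (c). We write down a cocycle on the cell complex, show that (c) gives it a primitive that vanishes on prescribed vectors, and then evaluate it on long paths.

\subsection{A Cocycle}\label{ssec:cocycle}

Write the closed path $t_1=xay$ as a product of arrows $f_1\cdots f_m$. Define a decomposable map $\Theta\colon C\to V'\otimes V$ on the cell of an arrow $g$ by
\[\Theta(p'[g]p)=\sum_{l\,:\,f_l=g^*}p'f_{>l}\otimes f_{<l}p,\]
and let $\Theta$ vanish on all other cells.

\begin{lem}\label{lem:theta}
The image of $\Theta d$ lies in $V't_1\otimes V+V'\otimes t_1V$. Moreover,
\begin{equation}\label{eq:theta}
\Theta(p'[t_j]p)\equiv p'\otimes t_{j+1}p+p't_{j+1}\otimes p\pmod{V'\otimes F_{j+1}}.
\end{equation}
\end{lem}

\begin{proof}
Only the $w_u$-cells contribute to $\Theta d$. The arrow cell part of $d(p'[w_u]p)$ is $\sum_{t(g)=u}\bigl(p'[g]g^*p+p'g[g^*]p\bigr)$. Applying $\Theta$ gives
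\[\sum_{s(f_l)=u}p'f_{>l}\otimes f_{\leq l}p+\sum_{t(f_l)=u}p'f_{\geq l}\otimes f_{<l}p.\]
Since $s(f_l)=t(f_{l+1})$, the term with index $l$ in the first sum cancels the term with index $l+1$ in the second. What remains is $p'\otimes t_1p+p't_1\otimes p$ if $u=v'$, and zero otherwise.

For \eqref{eq:theta}, the letter $x$ of $t_j$ pairs with $f_m=y$ and gives $p'\otimes t_{j+1}p$. The letter $y$ pairs with $f_1=x$ and gives $p't_{j+1}\otimes p$. Every other term has second factor $xb_1b_2yp$, where $b_1$ is a proper left subword of $a$ and $b_2$ is a proper right subword of $a^j$. This factor lies in $F_{j+1}$.
\end{proof}

\begin{ex}
In Example~\ref{ex:running}, we have $t_1=xg^*gy$. Thus $\Theta(p'[x]p)=p'\otimes xg^*gp$ and $\Theta(p'[g]p)=p'gy\otimes xp$.
\end{ex}

\subsection{A Primitive}

For finite-dimensional subspaces $E\subset V$ and $E'\subset V'$, put
\[\overline V=V/(F_4+E),\qquad \overline V{}'=V'/(F'_2+E').\]
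From now on we regard $\Theta$ as a map to $\overline V{}'\otimes\overline V$, so that $\Theta d=0$. We will enlarge $E$ and $E'$ finitely many times. Identities already obtained persist in the further quotients.

\begin{prop}\label{prop:primitive}
Let $U\subset V$ and $U'\subset V'$ be finite-dimensional. For suitable $E\supset U$ and $E'\supset U'$, there is a linear map $\varphi$ from the vertex cells to $\overline V{}'\otimes\overline V$ that vanishes on $V'\otimes U+U'\otimes V$ and satisfies
\begin{equation}\label{eq:primitive}
\Theta(p'[z]p)=\varphi(p'z\otimes p)+\varphi(p'\otimes zp)
\end{equation}
for every path of arrows $z$ and all $p'\in H'_{t(z)}$, $p\in H_{s(z)}$.
\end{prop}

\begin{proof}
\emph{Step 1: the identity on subspaces of finite codimension.} The map $\Theta\nu d=\Theta(\nu d+d\nu)$ comes from a negligible map, so it vanishes after we enlarge $E$ and $E'$. Thus $\Theta\nu$ kills boundaries in $\widetilde C$. Since $\varepsilon$ has finite rank on homology, $\Theta\nu\varepsilon$ takes the cycles into a finite-dimensional space. Enlarge $E$ to kill this space. Then
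\[\Theta\nu\varepsilon=\varphi_1d\]
for a linear map $\varphi_1$ on $\widetilde C$. Let $\varphi$ be the restriction of $\varphi_1\mu+\Theta\chi$ to the vertex cells.

Choose subspaces $H_u^\circ\subset H_u$ and $H_u^{\prime\circ}\subset H'_u$ of finite codimension so that the first and third negligible maps of Lemma~\ref{lem:compare} kill every $c=p'[g]p$ with $p'\in H^{\prime\circ}$ and $p\in H^\circ$. For such $c$,
\[\Theta c=\Theta\nu\varepsilon\mu c+\Theta\chi dc=\varphi_1d\mu c+\Theta\chi dc=(\varphi_1\mu+\Theta\chi)\,dc.\]
When $g$ is an arrow, this is \eqref{eq:primitive} for $z=g$.

\emph{Step 2: for any $p\in H_u$, we can enlarge $E$ so that $\varphi(H'_u\otimes p)=0$.} On vertex cells,
\[\varphi=\varphi_1i+\Theta\nu\varepsilon\xi+\Theta\chi.\]
The last two terms are decomposable, so they vanish on $H'_u\otimes p$ for large enough $E$.

To treat the first term, let $P_s$ denote the representable left module at $s$. The module $\cP\otimes_\cB D$ is a finite twisted complex with terms $P_s\otimes D(t)$. Its twisting maps are triangular and are finite sums of tensors. It is therefore the directed union of twisted subcomplexes $Z$, in each of which every $D(t)$ is replaced by a finite-dimensional subcomplex. The vector $p$ defines a morphism $P_u\to\cP\otimes_\cB D$ that factors through $D$ in the derived category. By (b), it becomes zero after induction to $A$. Since $A\otimes_\cB P_u$ is compact, the morphism $P_u\to Z$ already becomes zero after induction for some $Z$.

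On perfect modules, the functor $D'\otimes_\cB-$ with values in $\Calk$ factors through induction to $A$. Hence the chain map
\[H'_u\to D'\otimes_\cB Z\subset\widetilde C,\qquad p'\mapsto i(p'\otimes p),\]
is null-homotopic up to finite rank. So, for $p'$ in a subspace of finite codimension, $i(p'\otimes p)=dc$ with $c\in D'\otimes_\cB Z$. Then $\varphi_1i(p'\otimes p)=\Theta\nu\varepsilon c$. The map $\Theta\nu\varepsilon$ is decomposable, and the second factors of $D'\otimes_\cB Z$ are finite-dimensional. Thus one enlargement of $E$ kills all of these values. One more enlargement handles a complement of the subspace. By symmetry, for any $p'\in H'_u$ we can enlarge $E'$ so that $\varphi(p'\otimes H_u)=0$.

\emph{Step 3: the identity everywhere.} Choose finite-dimensional complements $W$ of $H^\circ$ and $W'$ of $H^{\prime\circ}$. Apply Step 2 to bases of $U$, of $W$, and of $gW$ for every arrow $g$, and likewise to bases of $U'$, $W'$, and $W'g$. Enlarge $E$ and $E'$ further so that they contain $U$ and $U'$, and so that $\Theta(p'[g]p)=0$ whenever $p\in W$ or $p'\in W'$. For $z=g$, both sides of \eqref{eq:primitive} now vanish if $p\in W$ or $p'\in W'$. Together with Step 1, this proves \eqref{eq:primitive} for every arrow and all $p'$, $p$. Summing over the letters of a path gives the general case.
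\end{proof}

\subsection{Evaluation on Long Paths}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Suppose that neither module is proper. By (a) and Lemma~\ref{lem:simple}(1), applied on both sides, $V$ and $V'$ are infinite-dimensional.

By Proposition~\ref{prop:indep}, the kernel of $t_2$ on $V$ has some finite dimension $\kappa$. Its cokernel is infinite-dimensional, because $t_2V\subset F_3$ and $t_3$ maps $V$ to $V/F_3$ with finite-dimensional kernel. Choose $U\subset V$ of dimension $\kappa+1$ with $U\cap t_2V=0$. Define $U_0=U$ and $U_j=U+t_2U_{j-1}$. Then $\dim U_j\geq\dim U_{j-1}+1$, so the spaces $t_2^jU$ span an infinite-dimensional space. Choose $U'\subset V'$ in the same way, and apply Proposition~\ref{prop:primitive}.

For $p'\in U'$, $p\in U$, and $z=t_2^{\,i}\,t_3\,t_2^{\,j}$, both terms on the right of \eqref{eq:primitive} vanish. So $\Theta(p'[z]p)=0$. We compute the same expression by applying \eqref{eq:theta} to each factor of $z$. A factor $t_2$ contributes terms whose second tensor factor lies in $F_3+t_3V+t_2V+U$, and this space is zero in $\overline V$. The factor $t_3$ contributes $p't_2^i\otimes t_4t_2^jp$, together with terms whose second factor lies in $F_4+U$. Therefore
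\begin{equation}\label{eq:vanish}
p't_2^i\otimes t_4t_2^jp=0\quad\text{in }\overline V{}'\otimes\overline V
\end{equation}
for all $i,j\geq0$, $p'\in U'$, and $p\in U$.

By Proposition~\ref{prop:indep}, the maps $t_4\colon V\to\overline V$ and $t_2\colon V'\to\overline V{}'$ have finite-dimensional kernels. The vectors $t_2^jp$ span an infinite-dimensional space, and so do the vectors $p't_2^{i-1}$ with $i\geq1$. We can thus make both factors in \eqref{eq:vanish} nonzero, which is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We now produce the data of Theorem~\ref{thm:alg} from a Legendrian without chords. Let $X$ be a Weinstein manifold, let $\alpha$ be a contact form on $\partial_\infty X$ with Reeb flow $T_s$, and let $\Lambda$ be a closed connected Legendrian with no chords. Replacing $\alpha$ by $-\alpha$ only reverses chords, so we assume that $\alpha$ is positive. The pushoffs $T_s\Lambda$, $s\in\mathbb R$, are pairwise disjoint.

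\subsection{Arches}

Identify the end of $X$ with a symplectization with Liouville form $r\alpha$. For $s_0<s_1$, choose a U-shaped arc $\gamma$ in the $(r,s)$ half-plane that agrees with the rays $s=s_0$ and $s=s_1$ for large $r$. The \dfn{arch}
\[L_{s_0,s_1}=\{(r,T_s\lambda):(r,s)\in\gamma,\ \lambda\in\Lambda\}\]
is an embedded exact cylindrical Lagrangian with boundary $T_{s_0}\Lambda\sqcup T_{s_1}\Lambda$.

Two arches meet only over the intersection points of their arcs. Suppose that their four end parameters are distinct. If the two intervals are nested or disjoint, the arcs can be chosen disjoint. If they interleave, the arcs can be chosen to cross once, and the arches then meet cleanly in one copy of $\Lambda$. By \cite{pozniak},
\begin{equation}\label{eq:arches}
HF(L_{s_0,s_1},L_{s_0',s_1'})\cong
\begin{cases}H^*(\Lambda;k)&\text{if the intervals interleave,}\\0&\text{otherwise.}\end{cases}
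\end{equation}

Let $\stp$ be a finite union of pushoffs of $\Lambda$. Wrap an arch by moving each end forward with the Reeb flow. An end approaches the next component of $\stp$ exponentially if there is one, and moves at unit speed forever if there is none. This wrapping is cofinal by (W1): take $\beta=\alpha/h$, where $h$ is a positive function comparable to the distance from $\stp$. The same holds for negative wrapping.

\subsection{Finite-Dimensional Morphism Spaces}

Put $L=L_{-1,1}$, and let $K$ be a linking disk of $\Lambda$.

\begin{lem}\label{lem:finite}
The object $L$ is zero in $\cW(X)$. The spaces $HW_\Lambda(L,L)$, $HW_\Lambda(L,K)$, and $HW_\Lambda(K,L)$ are finite-dimensional.
\end{lem}

\begin{proof}
Without a stop, $L$ wraps to $L_{c-1,c+1}$. With the stop $\Lambda$, it wraps to $L_{-\eta,c}$, where $\eta\to0$ and $c\to\infty$. So \eqref{eq:arches} gives $HW(L,L)=0$ and $HW_\Lambda(L,L)\cong H^*(\Lambda;k)$.

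The end $T_c\Lambda$ may cross $\partial_\infty K$ many times, so $HW_\Lambda(L,K)$ needs a separate argument. Identify a neighborhood of $\Lambda$ with a fiberwise convex neighborhood of the zero section in $J^1\Lambda$, so that $\alpha=dz-p\,dq$. Take it so small that $|z|<\frac12$ on it and that it misses $T_1\Lambda$. We may assume that it contains $S=\partial_\infty K$. For $0<\theta\leq1$, let $S_\theta$ be the image of $S$ under $(q,p,z)\mapsto(q,\theta p,\theta z)$. Fix a small $\eta_0>0$ such that $S$ misses $T_s\Lambda$ for $-\eta_0\leq s\leq0$. We claim that the image of every map
\begin{equation}\label{eq:cont}
HF(L_{-\eta,c},K)\to HW_\Lambda(L,K)
\end{equation}
has dimension at most $\dim HF(L_{-\eta_0,1},K)$. This bounds the dimension of the direct limit.

The compact set $\bigcup_{1\leq s\leq c+1}T_s\Lambda$ misses $\Lambda$, so it misses $S_\delta$ for some $\delta>0$. Decreasing $\eta$ can only enlarge the image of \eqref{eq:cont}, so assume $\eta<\delta\eta_0$. Move $S_\theta$ from $\theta=1$ to $\theta=\delta$ linearly in unit time. The value of $\alpha$ on the velocity is less than $\frac12$ in absolute value, and the isotopy misses $\bigcup_{-\eta\leq s\leq0}T_s\Lambda$. Extend it to a contact isotopy that is supported away from this set and whose Hamiltonian is less than $1$ in absolute value. Lift the result to a Hamiltonian isotopy $\psi_s$ of $X$. Then
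\[\psi_s^{-1}\bigl(L_{-\eta/(1+s),\,c+s}\bigr),\qquad 0\leq s\leq1,\]
is a positive isotopy that avoids $\Lambda$. Hence \eqref{eq:cont} factors through
\begin{align*}
HF(L_{-\eta/2,c+1},\psi_1K)&\cong HF(L_{-\eta/2,1},\psi_1K)\\
&\cong HF(L_{-\eta/2,1},K)\cong HF(L_{-\eta_0,1},K).
\end{align*}
Each isomorphism comes from an isotopy during which the two Lagrangians stay disjoint at infinity. This proves the claim. Reversing the direction of wrapping treats $HW_\Lambda(K,L)$.
\end{proof}

\subsection{Infinite-Dimensional Morphism Spaces}

The next lemma is where duality enters. We place stops at two copies of $\Lambda$ and compare the morphisms between the resulting modules in the two directions.

\begin{lem}\label{lem:infinite}
Neither the left nor the right module over $\cW(X,\Lambda)$ represented by $L$ is proper.
\end{lem}

\begin{proof}
Suppose that $\hom(L,-)$ is proper. Let $\stp=\Lambda\sqcup T_2\Lambda$, and consider the modules
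\[P_0=\hom(L_{-1,3},-),\qquad P_1=\hom(L_{1,3},-)\]
over $\cW(X,\stp)$. The cofinal wrapping $L_{-\eta,c}$ of $L_{-1,3}$ is also cofinal for the stop $\Lambda$ alone, and $L_{-1,3}\cong L$ in $\cW(X,\Lambda)$. So $P_0$ is the pullback of $\hom(L,-)$ along the removal of $T_2\Lambda$. It is therefore proper, and it vanishes on the linking disk of $T_2\Lambda$.

Likewise, $P_1$ is pulled back from $\cW(X,T_2\Lambda)$. A Hamiltonian lift of $T_2$ carries $(\Lambda,L)$ to $(T_2\Lambda,L_{1,3})$, so $P_1$ is proper. It vanishes on the linking disk of $\Lambda$. Thus Lemma~\ref{lem:duality} applies to $P_0$ and $P_1$. However, the Yoneda lemma and \eqref{eq:arches} give
\begin{align*}
\Hom(P_0,P_1)&\cong\varinjlim HF(L_{2-\eta,c},L_{-1,3})\cong H^*(\Lambda;k)\neq0,\\
\Hom(P_1,P_0)&\cong\varinjlim HF(L_{-\eta,c},L_{1,3})=0.
\end{align*}
This is a contradiction. For the right module, apply the same argument to $\hom(-,L_{-1,1})$ and $\hom(-,L_{-1,3})$, using negative wrapping.
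\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a nonempty closed Legendrian in the boundary of the plumbing has no chords, and let $\Lambda$ be one of its components. Perturb the cocores so that they miss $\Lambda$ at infinity. Let $\cB\subset\cW(X,\Lambda)$ be the full subcategory on the cocores and the linking disk $*=K$. It generates by (W2), and it is smooth by Lemma~\ref{lem:duality}. By (W2) and Theorem~\ref{thm:kl}, the quotient $\cB/*$ is identified with $A$.

Let $D=\hom(L,-)$ and $D'=\hom(-,L)$. Since $L$ is generated by $\cB$, we have $D'\otimes_\cB D\simeq\hom(L,L)$, and the induced modules $A\otimes_\cB D$ and $D'\otimes_\cB A$ are represented by the image of $L$ in $\cW(X)$. Lemma~\ref{lem:finite} therefore gives hypotheses (a), (b), and (c). By Theorem~\ref{thm:alg}, one of $D$ and $D'$ is proper. This contradicts Lemma~\ref{lem:infinite}.
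\end{proof}

\end{document}
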